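\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{conv}{Convention}
\newtheorem{claim}{\sc Claim}
\newenvironment{pfclaim}{\begin{trivlist}\item[]{\sc Proof of Claim.}}
{\hfill$\blacktriangleleft$\end{trivlist}}

\newcommand{\K}{\mathbf{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bD}{\blacklozenge}
\newcommand{\bB}{\blacksquare}
\newcommand{\zero}{\mathsf{zero}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\suc}{\mathsf{suc}}
\newcommand{\conf}{\mathsf{conf}}
\newcommand{\op}[2]{\langle #1\rangle_{#2}}

\title{Undecidability of unification and admissibility\\ in the modal logic $\K$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
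\maketitle

\begin{abstract}
We prove that unification in the basic modal logic $\K$ is undecidable, already
for formulas with one variable and no parameters. It follows that admissibility
of rules in $\K$ and unification in the description logic $\mathcal{ALC}$ are
undecidable. The proof replaces a nominal by a family of points that agree on
finitely many ground formulas, as in Enqvist's completeness proof for the hybrid
$\mu$-calculus, and uses the colour reduction of Cole and Vishkin to expose any
failure of agreement.
\end{abstract}

\section{Introduction}

A formula is unifiable in a logic if one of its substitution instances is a
theorem, and a rule is admissible if every substitution that turns its premise
into a theorem does the same for its conclusion. For the standard transitive
modal logics these notions are well understood. Rybakov showed that they are
decidable for $\mathbf{K4}$, $\mathbf{S4}$ and $\mathbf{GL}$ \cite{ryb}, Ghilardi
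described the unifiers \cite{ghi}, and Je\v{r}\'abek determined the complexity of
admissibility \cite{jer07}. On the negative side, Chagrov constructed a decidable
modal logic with undecidable admissibility \cite{cha}. Wolter and Zakharyaschev
proved that both problems are undecidable for $\K$ with the universal modality,
and for bimodal $\K$ with nominals \cite{wz}.

The case of $\K$ itself has been a central open problem of the area
\cite{wz,bg,jer15}, for two reasons. First, it asks whether the correct inference
rules of the least normal modal logic can be recognized by an algorithm. Second,
multi-modal $\K$ is a notational variant of $\mathcal{ALC}$, and unification was
proposed in description logic as a way of detecting redundant concepts \cite{bn}.
Unification is known to be decidable for the fragments $\mathcal{FL}_0$ and
$\mathcal{EL}$ \cite{bn,bm} and for the logic of deterministic frames \cite{bt},
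and $\K$ is known to have nullary unification type \cite{jer15}. We are not aware
of an earlier answer to the decision problem.

In the present work we show that the answer is negative. Unification in $\K$ is
$\Sigma^0_1$-complete, even with one variable and no parameters, and admissibility
is $\Pi^0_1$-complete. The lower bounds hold for every normal logic contained in
$\K+(\Box\Box p\to\Box\Box\Box p)$, and for $\mathcal{ALC}$, PDL and the modal
$\mu$-calculus (Theorem~\ref{t:main}). Unification with parameters is undecidable
for every normal logic contained in $\mathbf{KTB}$, or in $\mathbf{S5}_n$ with
$n\geq 2$ (Theorem~\ref{t:param}). Admissibility is undecidable for
$\mathbf{KD}$, $\mathbf{KT}$, CTL and CTL$^*$, and for $\mathbf{S4}_n$ and
$\mathbf{KD45}_n$ with $n\geq 2$ (Theorem~\ref{t:adm}).

Our starting point is the reduction of \cite{wz}, from which we take the coding of
counter machines and the ``defect'' formulas used to build unifiers. In that
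reduction a nominal names a spy point \cite{bs}, which every relevant point can
consult. To remove the nominal we use an idea from Enqvist's circular proof system
for the hybrid $\mu$-calculus \cite{enq}, which in turn develops the approach of
Sattler and Vardi \cite{sv}. There, a nominal occurs at many places in a
tree-shaped proof search. Only finitely many ground formulas about it matter, so
one can move to a part of the tree where these no longer change
\cite[Lemma~1]{enq} and treat the occurrences as a single point. In the same way,
our unifier will not need the spy point to be unique. It only needs nearby
candidates to agree on a finite set of ground formulas.

The difficulty is that a stable part of a model may be arbitrarily far away, or
may not exist, while a modal formula sees only a fixed distance. Moreover, the set
of ground formulas depends on the length of a computation, so the formula to be
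unified cannot mention it. We overcome this by showing that instability with
respect to \emph{any} finite set of formulas can be exposed by one definable bit,
within a distance that does not depend on the set. The tool is the deterministic
coin tossing of Cole and Vishkin \cite{cv,gps}. The bit is akin to the weak
$2$-colourings of Naor and Stockmeyer \cite{ns}, who also proved an undecidability
theorem for local algorithms. The general correspondence between such algorithms
and modal formulas is studied in \cite{hella}.

\section{Preliminaries}

\subsection{Unifiers and admissible rules}

We fix two disjoint countably infinite sets of atoms, the \emph{variables} and the
\emph{parameters}. The \emph{modal formulas} with $n\geq1$ diamonds are given by
the grammar
$$\varphi := a\mid\top\mid\neg\varphi\mid\varphi\wedge\varphi\mid\Diamond_i\varphi$$
where $a$ is an atom and $1\leq i\leq n$. The other connectives and the boxes are
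abbreviations, and we write $\Diamond$ for $\Diamond_1$. We put
$\Diamond^{\leq k}\varphi:=\bigvee_{j\leq k}\Diamond^j\varphi$, including the
disjunct $\Diamond^0\varphi=\varphi$, and dually for $\Box^{\leq k}$. A formula is
\emph{ground} if it contains no variables, and \emph{closed} if it contains no
atoms.

Kripke models and the relation $\M,w\Vdash\varphi$ are defined as usual
\cite{brv}. We write $R[w]$ for the set of $R$-successors of $w$, and recall that
truth of modal formulas is invariant under generated submodels. The logic $\K_n$
is the decidable set of modal formulas that are true at all points of all models,
and $\K=\K_1$.

A \emph{substitution} maps variables to formulas and leaves parameters unchanged.
In order to cover richer languages at the same time, we use the following liberal
terminology.

\begin{defi}
A \emph{logic} is a set $L$ of formulas, in a language extending the modal
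language with $n$ diamonds, that contains all substitution instances of members of
$\K_n$. A \emph{model of $L$} is a Kripke model together with a truth set for each
formula of the language, such that the usual clauses hold for atoms, boolean
connectives and diamonds, and all members of $L$ are true everywhere.
\end{defi}

Given such a model $\M$ and a substitution $\sigma$, let $\M^\sigma$ be the Kripke
model obtained by reinterpreting each variable $z$ as the truth set of
$\sigma(z)$. For every modal formula $\varphi$, an immediate induction gives
\begin{equation}\label{e:subst}
\M,w\Vdash\sigma(\varphi)\quad\text{iff}\quad\M^\sigma,w\Vdash\varphi.
\end{equation}

\begin{defi}
A substitution $\sigma$ is a \emph{unifier} of $\varphi$ in $L$ if
$\sigma(\varphi)\in L$. A rule $\varphi/\psi$ is \emph{admissible} in $L$ if every
unifier of $\varphi$ is a unifier of $\psi$. The \emph{unification problem} asks
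whether a given parameter-free formula has a unifier, and the \emph{admissibility
problem} asks whether a given parameter-free rule is admissible. In
\emph{unification with parameters} the input may be any formula.
\end{defi}

If no instance of $\bot$ belongs to $L$, then $\varphi$ is unifiable iff
$\varphi/\bot$ is not admissible. If $L$ is decidable, then a search through all
substitutions shows that unification is in $\Sigma^0_1$ and admissibility is in
$\Pi^0_1$.

\begin{defi}
The \emph{definable diamonds} are the operators on formulas that are generated by
composition and finite disjunction from the diamonds $\Diamond_i$ and the
\emph{tests} $\varphi\mapsto\alpha\wedge\varphi$, where $\alpha$ is a modal
formula.
\end{defi}

In every model, a definable diamond is the diamond of a binary relation. This
relation is obtained by composition and union from the accessibility relations and
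the identity relations on the truth sets of the test formulas.

\subsection{Counter machines}

A \emph{machine} has a finite set $Q$ of states, with distinct initial and final
states $q_0$ and $q_f$, and two counters. Each state $q\neq q_f$ carries one
instruction, of one of the following forms:
\begin{itemize}
\item increment counter $i$ and go to $q'$;
\item if counter $i$ is zero go to $q'$, otherwise decrement it and go to $q''$.
\end{itemize}
A \emph{configuration} is a triple $(q,m_1,m_2)\in Q\times\mathbb N\times\mathbb N$.
The \emph{run} is the sequence of configurations $\gamma_0,\gamma_1,\dots$ starting
from $\gamma_0=(q_0,0,0)$, and the machine \emph{halts} if the run reaches $q_f$.

\begin{prop}[Minsky \cite{min}]\label{p:minsky}
The set of machines that halt is $\Sigma^0_1$-complete.
\end{prop}

It will be convenient to present the instructions uniformly. Let $\zero$, $\id$
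and $\suc$ be the functions on $\mathbb N$ that send $n$ to $0$, $n$ and $n+1$
respectively. An increment of the first counter is represented by the \emph{move}
$(q,\id,\id)\mapsto(q',\suc,\id)$. A conditional decrement of the first counter is
represented by the two moves
$$(q,\zero,\id)\mapsto(q',\zero,\id),\qquad (q,\suc,\id)\mapsto(q'',\id,\id).$$
The second counter is treated symmetrically. Then $\gamma'$ is the next
configuration after $\gamma$ iff there are a move
$(q,f_1,f_2)\mapsto(q',g_1,g_2)$ and numbers $n_1,n_2$ such that
\begin{equation}\label{e:move}
\gamma=(q,f_1(n_1),f_2(n_2))\quad\text{and}\quad\gamma'=(q',g_1(n_1),g_2(n_2)).
\end{equation}
Note that in every move, $f_i=\zero$ iff $g_i=\zero$.

\section{Stable points}

In this section we prove the lemma that will take the place of a nominal. We fix a
definable diamond $\bD$, and write $\leadsto$ for its relation in the model under
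consideration.

\begin{defi}
Let $\Gamma$ be a finite set of modal formulas. A point $v$ is
\emph{$\Gamma$-stable} if every $u$ with $v\leadsto u$ satisfies the same members
of $\Gamma$ as $v$.
\end{defi}

\subsection{Colourings}

\begin{defi}
A \emph{$k$-colouring} is a sequence $\chi=(\chi_0,\dots,\chi_{k-1})$ of modal
formulas such that exactly one of them is true at each point of each model. We
write $\chi(v)$ for the index of the formula true at $v$. A point $v$ is
\emph{$\chi$-stable} if $\chi(u)=\chi(v)$ whenever $v\leadsto u$.
\end{defi}

The next proposition is one round of the procedure from \cite{cv}, carried out
with formulas.

\begin{prop}\label{p:reduce}
Let $\chi$ be a $k$-colouring with $k>6$. Then there is a $k'$-colouring $\chi'$
with $k'<k$, built from $\chi$ by boolean connectives and $\bD$, such that in every
model each $\chi'$-stable point is $\chi$-stable.
\end{prop}

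\begin{proof}
Let $l=\lceil\log_2k\rceil$ and $k'=2l$. If $l=3$ then $k'=6<k$, and if $l\geq4$
then $k'\leq2^{l-1}<k$. For $a<k$ and $i<l$, let $\mathrm{bit}_i(a)$ be the $i$-th
binary digit of $a$, and put
$$E_i:=\bigvee\{\chi_a\wedge\bD\chi_b\mid a,b<k,\
\mathrm{bit}_i(a)\neq\mathrm{bit}_i(b)\}.$$
Thus $E_i$ holds at $v$ iff the colour of some $\leadsto$-successor of $v$ differs
from that of $v$ in digit $i$. Let $i(v)$ be the least $i$ such that $E_i$ holds at
$v$, or $0$ if there is none. Define
$$\chi'(v):=2\,i(v)+\mathrm{bit}_{i(v)}(\chi(v)).$$
This number is below $k'$ and is determined by the truth values of the formulas
$\chi_a$ and $E_i$ at $v$. So $\chi'$ is given by boolean combinations of these
formulas, which do not depend on the model.

Suppose that $v$ is not $\chi$-stable. Then $E_{i(v)}$ holds at $v$, so there is
some $u$ with $v\leadsto u$ such that $\chi(u)$ and $\chi(v)$ differ in digit
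$i(v)$. If $i(u)\neq i(v)$, then $\chi'(u)$ and $\chi'(v)$ have different quotients
on division by two. If $i(u)=i(v)$, they have different remainders. In both cases
$v$ is not $\chi'$-stable.
\end{proof}

\subsection{The stability lemma}

\begin{lemma}\label{l:stable}
For every finite set $\Gamma$ of modal formulas there is a formula $\beta$, built
from $\Gamma$ by boolean connectives and $\bD$, with the following property. For
every point $v$ of every model, there is a point $u$, reachable from $v$ in at most
five $\leadsto$-steps, such that $u$ is $\Gamma$-stable or $u$ and $v$ disagree on
$\beta$.
\end{lemma}

\begin{proof}
Colour each point by the set of members of $\Gamma$ that it satisfies, and apply
Proposition~\ref{p:reduce} until at most six colours remain. This gives a colouring
$\chi$ with at most six colours for which every $\chi$-stable point is
$\Gamma$-stable. Put
$$\beta:=\bigvee_{a<b}(\chi_a\wedge\bD\chi_b),$$
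so that $\beta$ holds at a point iff it has a successor of larger colour.

Suppose that all points within five steps of $v$ agree with $v$ on $\beta$, and
that none of them is $\Gamma$-stable. If $\beta$ is true at $v$, then each of these
points has a successor of larger colour. If $\beta$ is false at $v$, then none of
them has a successor of larger colour. But each has a successor of different
colour, since it is not $\chi$-stable, and hence one of smaller colour. In either
case we obtain a path $v=v_0\leadsto v_1\leadsto\dots\leadsto v_6$ on which the
colours are strictly monotone. This requires seven colours, a contradiction.
\end{proof}

The modal depth of $\beta$ grows with $\Gamma$, but the number five does not. This
is what allows a formula written down in advance to make use of $\beta$.

\section{Undecidability with parameters}

In this section we associate with each machine a formula $\Phi(x)$ that is
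unifiable in $\K$ iff the machine halts. The formula has one variable and one
diamond. It also contains parameters, which will be removed in
Section~\ref{s:without}.

\begin{conv}
We fix a machine, with run $\gamma_0,\gamma_1,\dots$ as above. The set of
\emph{labels} is $\Lambda=Q\cup\{\mathsf h,\mathsf c_1,\mathsf c_2\}$. For each
$a\in\Lambda$ we take a parameter $p_a$ and put
$\ell_a:=p_a\wedge\bigwedge_{b\neq a}\neg p_b$, so that the formulas $\ell_a$ are
mutually exclusive in all models. We write $H,C_1,C_2$ for
$\ell_{\mathsf h},\ell_{\mathsf c_1},\ell_{\mathsf c_2}$. A point satisfying $H$ is
called a \emph{hub}.
\end{conv}

\subsection{The formula $\Phi$}

For $i\in\{1,2\}$ we define
$$\op{\zero}{i}\varphi:=C_i\wedge\neg\Diamond C_i,\qquad
\op{\id}{i}\varphi:=C_i\wedge\varphi,\qquad
\op{\suc}{i}\varphi:=C_i\wedge\Diamond(C_i\wedge\varphi).$$
The \emph{numerals} are the ground formulas $N_{i,0}:=C_i\wedge\neg\Diamond C_i$
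and $N_{i,m+1}:=\op{\suc}{i}N_{i,m}$. Every $N_{i,m}$ implies $C_i$. Hence, for
each $f\in\{\zero,\id,\suc\}$,
\begin{equation}\label{e:num}
(\op{f}{i}N_{i,n}\leftrightarrow N_{i,f(n)})\in\K.
\end{equation}
Next we put
$$\conf(q,\varphi_1,\varphi_2):=\Diamond(\ell_q\wedge\Diamond\varphi_1\wedge\Diamond\varphi_2),$$
and for a configuration $\gamma=(q,m_1,m_2)$ we write $[\gamma]$ for the ground
formula $\conf(q,N_{1,m_1},N_{2,m_2})$.

\begin{defi}
Let $\mathsf{Step}(x)$ be the conjunction, over all moves
$(q,f_1,f_2)\mapsto(q',g_1,g_2)$ of the machine, of the implications
\begin{equation}\label{e:step}
\conf(q,\op{f_1}{1}x,\op{f_2}{2}x)\to\conf(q',\op{g_1}{1}x,\op{g_2}{2}x).
\end{equation}
Let $\bD$ be the definable diamond
$\bD\varphi:=\Diamond^{\leq4}(H\wedge\varphi)$, and let $\bB$ be its dual. We
define
\begin{align*}
\mathsf{Link}&:=\Box^{\leq3}\big((C_1\vee C_2)\to\Diamond H\big),\\
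\Psi(x)&:=[\gamma_0]\wedge\neg\Diamond\ell_{q_f}\wedge\mathsf{Link}\wedge\mathsf{Step}(x),\\
\Phi(x)&:=\big(H\wedge\bB^5\Psi(x)\big)\to\big(\bD^5x\wedge\bD^5\neg x\big).
\end{align*}
\end{defi}

Clearly $\Phi$ is computable from the machine. From now on, $v\leadsto u$ means
that $u$ is a hub reachable from $v$ in at most four steps. This relation is
reflexive on hubs. So at a hub, $\bD^5$ and $\bB^5$ range over the hubs reachable
in \emph{at most} five $\leadsto$-steps.

Informally, $\Psi(x)$ says that a hub sees the initial configuration, sees no final
one, and sees the next configuration whenever it sees one that is selected by $x$.
The formula $\Phi(x)$ says that if all nearby hubs satisfy $\Psi(x)$, then $x$ tells
two of them apart.

\subsection{The machine graph}

\begin{defi}
The \emph{machine graph} $\G$ has the following vertices and edges:
\begin{itemize}
\item a vertex $h$ with label $\mathsf h$, which has an edge to each configuration
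in the run;
\item each configuration $(q,m_1,m_2)$ in the run, with label $q$ and edges to
$(1,m_1)$ and $(2,m_2)$;
\item a vertex $(i,m)$ for each $i\in\{1,2\}$ and $m\in\mathbb N$, with label
$\mathsf c_i$, an edge to $h$, and an edge to $(i,m-1)$ if $m>0$.
\end{itemize}
We view $\G$ as a Kripke model in which $p_a$ is true exactly at the vertices with
label $a$. The interpretation of $x$ is left open.
\end{defi}

\begin{prop}\label{p:graph}
If the machine does not halt, then $\Phi(x)$ is false at $h$ for every
interpretation of $x$ in $\G$.
\end{prop}

\begin{proof}
Let $X$ be the interpretation of $x$. Since $h$ is the only hub, $\Phi(x)$ is
equivalent at $h$ to $\Psi(x)\to(x\wedge\neg x)$. So we must show that $\Psi(x)$
holds at $h$. The conjuncts $[\gamma_0]$ and $\mathsf{Link}$ hold by construction,
and $\neg\Diamond\ell_{q_f}$ holds because the machine does not halt.

For $\mathsf{Step}(x)$, observe that $\op{\zero}{i}x$ is true exactly at $(i,0)$.
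For $f\in\{\id,\suc\}$, the formula $\op{f}{i}x$ is true exactly at the vertices
$(i,f(n))$ with $(i,n)\in X$. Suppose that the antecedent of (\ref{e:step}) holds at
$h$. Then the run contains a configuration $(q,f_1(n_1),f_2(n_2))$, where
$(i,n_i)\in X$ unless $f_i=\zero$. By (\ref{e:move}) the run also contains
$(q',g_1(n_1),g_2(n_2))$. Since $f_i=\zero$ iff $g_i=\zero$, the formula
$\op{g_i}{i}x$ is true at $(i,g_i(n_i))$ for both $i$. So the consequent of
(\ref{e:step}) holds at $h$.
\end{proof}

\subsection{Building a unifier}

\begin{prop}\label{p:unifier}
If the machine halts, then there is a ground formula $\theta$ such that
$\Phi(\theta)\in\K$.
\end{prop}

\begin{proof}
Let the run be $\gamma_0,\dots,\gamma_T$, where $\gamma_T$ has state $q_f$. For
each $t<T$, fix a move and numbers $n_1^t,n_2^t$ that lead from $\gamma_t$ to
$\gamma_{t+1}$ as in (\ref{e:move}). Put
$$\Gamma:=\{[\gamma_0],\dots,[\gamma_T]\},\qquad
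\delta_t:=[\gamma_0]\wedge\dots\wedge[\gamma_t]\wedge\neg[\gamma_{t+1}]\quad(t<T).$$
The \emph{defect} formulas $\delta_t$ are mutually exclusive boolean combinations
of members of $\Gamma$. Let $\beta$ be the formula that Lemma~\ref{l:stable}
provides for $\Gamma$ and $\bD$. It is ground, since $H$ and the members of
$\Gamma$ are. We define
$$\theta:=(H\wedge\beta)\vee
\bigvee_{t<T}\Big(\Diamond(H\wedge\delta_t)\wedge\big(N_{1,n_1^t}\vee N_{2,n_2^t}\big)\Big).$$
Consider an arbitrary Kripke model.

\begin{claim}\label{c:stable}
The formula $\Psi(\theta)$ is false at every $\Gamma$-stable hub.
\end{claim}

\begin{pfclaim}
Suppose that $u$ is a $\Gamma$-stable hub satisfying $\Psi(\theta)$. Then
$[\gamma_0]$ is true at $u$. The formula $[\gamma_T]$ is false at $u$, because it
implies $\Diamond\ell_{q_f}$. So $\delta_t$ is true at $u$ for some $t<T$.

Let $w$ be a point that satisfies $C_i$ and is reachable from $u$ in at most three
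steps. By $\mathsf{Link}$, some successor of $w$ is a hub. Every such successor
$u'$ satisfies $u\leadsto u'$, so by stability it satisfies $\delta_t$ and no other
defect formula. Hence $\Diamond(H\wedge\delta_s)$ is true at $w$ iff $s=t$. Since
the labels are mutually exclusive, $w$ satisfies neither $H$ nor any numeral for the
other counter. We conclude that
\begin{equation}\label{e:local}
w\Vdash\theta\quad\text{iff}\quad w\Vdash N_{i,n_i^t}.
\end{equation}

The truth value of $\op{f}{i}\theta$ at a point depends on $\theta$ only through
the $C_i$-points at most one step away. So by (\ref{e:local}) and (\ref{e:num}), the
formulas $\op{f}{i}\theta$ and $N_{i,f(n_i^t)}$ agree at all points two steps from
$u$, for every $f$. Now take the move that was fixed for $t$. With $\theta$ in place
of $x$, its implication (\ref{e:step}) has the same truth value at $u$ as
$[\gamma_t]\to[\gamma_{t+1}]$. The latter is false at $u$, since $\delta_t$ is
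true. This contradicts $\mathsf{Step}(\theta)$.
\end{pfclaim}

To finish the proof, suppose that a point $v$ satisfies
$H\wedge\bB^5\Psi(\theta)$. All points within five $\leadsto$-steps of $v$ are hubs
satisfying $\Psi(\theta)$, so by Claim~\ref{c:stable} none of them is
$\Gamma$-stable. By Lemma~\ref{l:stable}, one of them disagrees with $v$ on
$\beta$. At hubs all numerals are false, so $\theta$ agrees with $\beta$ there.
Hence $v$ satisfies both $\bD^5\theta$ and $\bD^5\neg\theta$, as required.
\end{proof}

\begin{theo}\label{t:core}
The following are equivalent: (a) the machine halts, (b) $\Phi$ has a ground
unifier in $\K$, (c) $\Phi$ is unifiable in $\K$, (d) $\Phi$ is true at $h$ for some
interpretation of $x$ in $\G$.
\end{theo}

\begin{proof}
The step (a) $\Rightarrow$ (b) is Proposition~\ref{p:unifier}, and (b)
$\Rightarrow$ (c) is trivial. For (c) $\Rightarrow$ (d), interpret the remaining
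atoms arbitrarily in $\G$ and apply (\ref{e:subst}) to a unifier. Finally, (d)
$\Rightarrow$ (a) is Proposition~\ref{p:graph}.
\end{proof}

\section{Undecidability without parameters}\label{s:without}

In this section we remove the parameters, and transfer the result to other logics.
Proposition~\ref{p:unifier} holds in all models, so the only task is to find a copy
of the machine graph inside a model of the logic in question.

\subsection{Interpretations}

\begin{defi}
An \emph{interpretation} $I$ consists of a modal formula $\lambda_a$ for each
$a\in\Lambda$ and a definable diamond $D$, none of which contains $x$. The formula
$\varphi^I$ results from $\varphi$ by replacing each $p_a$ with $\lambda_a$ and
$\Diamond$ with $D$. A model $\M$ \emph{realizes} $\G$ under $I$ if the vertices of
$\G$ are points of $\M$ and, for each vertex $v$:
\begin{itemize}
\item $\lambda_a$ is true at $v$ iff $v$ has label $a$;
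\item the successors of $v$ under the relation of $D$ are exactly its successors in
$\G$.
\end{itemize}
\end{defi}

\begin{lemma}\label{l:transfer}
Let $I$ be an interpretation in the language with $n$ diamonds.
\begin{enumerate}
\item If the machine halts, then $\Phi^I$ has a unifier in $\K_n$ that changes only
$x$, and uses only atoms that occur in $I$.
\item If the machine does not halt and $\M$ realizes $\G$ under $I$, then
$\M,h\nVdash\Phi^I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a model $\M$, let $\M^I$ have the same points and the same interpretation of
$x$. Its accessibility relation is the relation of $D$, and it interprets $p_a$ as
the truth set of $\lambda_a$. For formulas $\varphi$ built from $x$ and the $p_a$,
induction shows that $\M,w\Vdash\varphi^I$ iff $\M^I,w\Vdash\varphi$. The formula
$\theta$ from Proposition~\ref{p:unifier} is built from the $p_a$, and so
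$\Phi^I(\theta^I)=(\Phi(\theta))^I$ is true in all models. This proves (1). For
(2), $\G$ is a generated submodel of $\M^I$, and Proposition~\ref{p:graph} applies.
\end{proof}

Most of our interpretations have a common form. The \emph{kind} of a vertex $(i,m)$
is the pair $(\mathsf c_i,m\bmod3)$, and the kind of any other vertex is its label.
Let $O$ consist of all pairs of kinds of the forms
$$\big(\mathsf h,q\big),\qquad\big(q,(\mathsf c_i,r)\big),\qquad
\big((\mathsf c_i,r+1),(\mathsf c_i,r)\big),\qquad\big((\mathsf c_i,r),\mathsf h\big),$$
where $q\in Q$, $i\in\{1,2\}$ and $r\in\mathbb Z/3$. The kinds of the endpoints of
any edge of $\G$ form a pair in $O$, and the relation $O$ is irreflexive and
asymmetric. We number the kinds $1,\dots,k$, including one for each $q\in Q$.

Given formulas $\kappa_1,\dots,\kappa_k$, let $I(\kappa)$ be the following
interpretation. The formula $\lambda_a$ is the disjunction of the $\kappa_j$ for
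the kinds $j$ that belong to the label $a$, and
$$D\varphi:=\bigvee_{(j,j')\in O}\big(\kappa_j\wedge\Diamond(\kappa_{j'}\wedge\varphi)\big).$$
Here $\Diamond$ may itself stand for a definable diamond. We write $R$ for its
relation.

\begin{prop}\label{p:kinds}
Suppose that the vertices of $\G$ are points of $\M$, and that:
\begin{enumerate}
\item a vertex satisfies $\kappa_j$ iff it has kind $j$;
\item an $R$-successor of a vertex that is not itself a vertex satisfies no
$\kappa_j$;
\item on the vertices, $R$ contains the edge relation of $\G$ and is contained in
its reflexive and symmetric closure.
\end{enumerate}
Then $\M$ realizes $\G$ under $I(\kappa)$.
\end{prop}

\begin{proof}
The condition on labels follows from (1). By (1) and (2), the $D$-successors of a
vertex $v$ are the vertices $w\in R[v]$ for which the kinds of $v$ and $w$ form a
pair in $O$. By (3) these include all successors of $v$ in $\G$. There are no
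others, since the kinds of a loop or of a reversed edge do not form a pair in $O$.
\end{proof}

\subsection{Unification}

We are now in a position to prove our main theorem.

\begin{theo}\label{t:main}
Let $L$ be a logic such that every frame $(W,R)$ with $R^3\subseteq R^2$ carries a
model of $L$ in which $R$ interprets $\Diamond$. Then unification in $L$ is
$\Sigma^0_1$-hard, even for parameter-free modal formulas with one variable, and
admissibility in $L$ is $\Pi^0_1$-hard. In particular, unification in $\K$ is
$\Sigma^0_1$-complete and admissibility in $\K$ is $\Pi^0_1$-complete.
\end{theo}

\begin{proof}
For $1\leq j\leq k$ we define closed formulas
$$\eta_j:=\Diamond^{j-1}\top\wedge\Box^j\bot,\qquad
\kappa_j:=\Diamond^k\top\wedge\Diamond\eta_j\wedge\bigwedge_{i\neq j}\neg\Diamond\eta_i.$$
Let $I=I(\kappa)$. Then $\Phi^I$ is computable from the machine, and $x$ is its only
atom. If the machine halts, $\Phi^I$ is unifiable in $L$ by
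Lemma~\ref{l:transfer}(1).

Suppose that it does not halt. Let $W$ consist of the vertices of $\G$ and new
points $d_1,\dots,d_k,o$. Define $R$ as follows:
\begin{itemize}
\item a vertex of kind $j$ sees its successors in $\G$, the point $d_j$ and the
point $o$;
\item $d_j$ sees exactly the points $d_i$ with $i<j$;
\item $o$ sees every point, including itself.
\end{itemize}
From a vertex or from $o$, every point is reachable in exactly two steps. The points
$d_j$ form a transitive generated subframe. Hence $R^3\subseteq R^2$, and $(W,R)$
carries a model $\M$ of $L$.

The formula $\eta_j$ says that the longest path from the current point has length
$j-1$. Infinite paths start at $o$ and at every vertex, so $\eta_j$ is true exactly
at $d_j$. Therefore a vertex satisfies $\kappa_j$ iff it has kind $j$. No $d_i$
satisfies $\Diamond^k\top$, and $o$ satisfies all of the $k\geq2$ formulas
$\Diamond\eta_i$, so none of these points satisfies any $\kappa_j$. All this is
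independent of the valuation. By Proposition~\ref{p:kinds}, $\M^\sigma$ realizes
$\G$ under $I$ for every substitution $\sigma$. By Lemma~\ref{l:transfer}(2) and
(\ref{e:subst}), $\sigma(\Phi^I)$ is false at $h$ in $\M$, and so does not belong to
$L$.

Thus $\Phi^I$ is unifiable iff the machine halts, and $\Phi^I/\bot$ is admissible
iff it does not. The lower bounds follow from Proposition~\ref{p:minsky}, and the
upper bounds for $\K$ from its decidability.
\end{proof}

The condition $R^3\subseteq R^2$ corresponds to $\Box\Box p\to\Box\Box\Box p$. So
the theorem covers every normal logic between $\K$ and
$\K+(\Box\Box p\to\Box\Box\Box p)$, whereas both problems are decidable for
$\mathbf{K4}=\K+(\Box p\to\Box\Box p)$ \cite{ryb}. It also covers the logics of all
Kripke models in richer languages, such as $\K_n$, tense logic, PDL and the modal
$\mu$-calculus. Written in the notation of description logic, it says that
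solvability of an equation $C\equiv\top$ in $\mathcal{ALC}$ is undecidable, with one
role name and one concept variable.

\begin{cor}
The admissible rules of $\K$ have no recursively enumerable basis. Moreover, there
is no computable function $F$ such that every $\K$-unifiable parameter-free formula
$\varphi$ has a unifier of modal depth at most $F(\varphi)$.
\end{cor}

\begin{proof}
A basis is a set of admissible rules from which all admissible rules are derivable
over $\K$. A recursively enumerable basis would make admissibility recursively
enumerable, contrary to $\Pi^0_1$-hardness. For the second statement, replacing all
atoms in a unifier of $\varphi$ by $\bot$ gives a closed unifier of no greater
depth. Up to equivalence there are finitely many closed formulas of each depth, and
they can be listed effectively. So $F$ would give a decision procedure.
\end{proof}

\subsection{Serial, reflexive and multi-agent logics}

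Over serial frames every closed modal formula is equivalent to $\top$ or $\bot$. So
parameter-free unification is decidable for logics like $\mathbf{KD}$,
$\mathbf{KT}$ and $\mathbf{S5}_n$: it suffices to try $\top$ and $\bot$ for each
variable. The other two problems are a different matter.

\begin{theo}\label{t:param}
Let $L$ be a normal modal logic contained in $\mathbf{KTB}$, or contained in
$\mathbf{S5}_n$ with $n\geq2$. Then unification with parameters in $L$ is
$\Sigma^0_1$-hard, even for formulas with one variable.
\end{theo}

\begin{proof}
It suffices to compute a ground interpretation $I$ under which some model $\M$ of
$L$ realizes $\G$. Indeed, every $\M^\sigma$ then realizes $\G$ as well. So by
Lemma~\ref{l:transfer} and (\ref{e:subst}), $\Phi^I$ is unifiable iff the machine
halts.

\paragraph{Case: $L\subseteq\mathbf{KTB}$.}
Let $\kappa_1,\dots,\kappa_k$ be distinct parameters and $I=I(\kappa)$. Take the
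reflexive and symmetric closure of $\G$, make $\kappa_j$ true exactly at the
vertices of kind $j$, and apply Proposition~\ref{p:kinds}.

\paragraph{Case: $L\subseteq\mathbf{S5}_n$.}
Add two points $e^-,e^+$ for each edge $e$ of $\G$. The $R_1$-class of a vertex $v$
consists of $v$, the points $e^-$ for edges leaving $v$, and the points $e^+$ for
edges entering $v$. The $R_2$-classes are the pairs $\{e^-,e^+\}$ and the singletons
of vertices. Any further relations are the identity. Let $p_a$ be true exactly at
the vertices with label $a$. Let two new parameters $p^-$ and $p^+$ be true exactly
at the points $e^-$ and $e^+$ respectively. This model realizes $\G$ under the
interpretation given by $\lambda_a:=p_a$ and
$$D\varphi:=\Diamond_1\Big(p^-\wedge\Diamond_2\Big(p^+\wedge
\Diamond_1\Big(\varphi\wedge\bigvee_{a\in\Lambda}p_a\Big)\Big)\Big).\qedhere$$
\end{proof}

For admissibility no parameters are available. Instead, we let a counter-model to
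the conclusion of a rule supply the points that mark the kinds.

\begin{theo}\label{t:adm}
Let $\mathcal C$ be the class of serial frames, the class of reflexive frames, or
the class of $\mathbf{S4}_n$-frames or of $\mathbf{KD45}_n$-frames for some
$n\geq2$. Let $L$ be the logic of $\mathcal C$ in a language that extends the modal
one and is invariant under generated submodels. Then admissibility in $L$ is
$\Pi^0_1$-hard. In particular this holds for $\mathbf{KD}$, $\mathbf{KT}$,
$\mathbf{S4}_n$, $\mathbf{KD45}_n$, and the state formulas of CTL and CTL$^*$.
\end{theo}

\begin{proof}
In the two multi-agent cases we let $\Diamond$ abbreviate $\Diamond_1\Diamond_2$,
with relation $R$, and we put $\Box_*:=\Box_2$ and $Z(w):=R_2[w]$. In the other two
cases we put $\Box_*\varphi:=\varphi$ and $Z(w):=\{w\}$. The set $Z(w)$ is always
non-empty.

We first describe how to extend a model $\N$ over $\mathcal C$. Suppose we are given
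a set $U$ of new points, and for each $u\in U$ a non-empty set $S(u)$ of new or old
points. In the multi-agent cases we also add an auxiliary point $m_{uw}$ for each
$u\in U$ and $w\in S(u)$, and write $M_u$ for $\{m_{uw}\mid w\in S(u)\}$. Old points
keep their successors, and the other points get theirs as follows.
\begin{itemize}
\item For serial or reflexive frames, $R[u]=\{u\}\cup S(u)$.
\item For $\mathbf{KD45}_n$, we set $R_1[u]=R_1[m_{uw}]=M_u$, $R_2[u]=\{u\}$ and
$R_2[m_{uw}]=R_2[w]$.
\item For $\mathbf{S4}_n$, we set $R_1[u]=\{u\}\cup M_u$, $R_1[m_{uw}]=\{m_{uw}\}$,
$R_2[u]=\{u\}$ and $R_2[m_{uw}]=\{m_{uw}\}\cup R_2[w]$.
\end{itemize}
Relations $R_i$ with $i>2$ are the identity on the added points, and the valuation
there is arbitrary. In each case the frame belongs to $\mathcal C$, and $\N$ is a
generated submodel. Furthermore, $Z(u)=\{u\}$, and $R[u]$ consists of
$\bigcup_{w\in S(u)}Z(w)$, possibly $u$ itself, and, in the case of
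$\mathbf{S4}_n$ only, the members of $M_u$.

Take variables $y_0,\dots,y_k$ distinct from $x$. For $0\leq j\leq k$ put
$$e_j:=y_j\wedge\bigwedge_{i\neq j}\neg y_i,\qquad\mu_j:=\Box^{\leq2}e_j,$$
and for $1\leq j\leq k$ put $\kappa_j:=\Diamond\mu_0\wedge\Diamond\mu_j$. Let
$I=I(\kappa)$. We show that the rule
$$\Phi^I\ \Big/\ \neg\bigwedge_{j=0}^k\Diamond\Box_*\mu_j$$
is admissible iff the machine does not halt.

\medskip
\textbf{Left to right:} Suppose that the machine halts. By
Lemma~\ref{l:transfer}(1) the premise has a unifier that leaves the conclusion
unchanged. But the conclusion is not in $L$. To refute it, take the disjoint union
of $k+1$ one-point models with reflexive relations, the $j$-th satisfying $e_j$, and
add one point $u$ with all old points in $S(u)$. So the rule is not admissible.

\medskip
\textbf{Right to left:} Suppose that the machine does not halt, and that $\sigma$
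does not unify the conclusion. Then some model $\N$ over $\mathcal C$ has points
$b_0,\dots,b_k$ with $\N,b_j\Vdash\sigma(\Box_*\mu_j)$. Extend $\N$ to $\N'$, taking
$U$ to be the set of vertices of $\G$. For a vertex $v$ of kind $j$, let $S(v)$
consist of $b_0$, $b_j$ and the successors of $v$ in $\G$. Put $\M:=(\N')^\sigma$. By
invariance and (\ref{e:subst}), all points of $Z(b_j)$ satisfy $\mu_j$ in $\M$.

\begin{claim}
The model $\M$ satisfies the hypotheses of Proposition~\ref{p:kinds}.
\end{claim}

\begin{pfclaim}
Condition (3) holds by construction. Call $w$ an \emph{$i$-marker} if it satisfies
$\mu_i$, that is, if all points within two $R$-steps of $w$ satisfy $e_i$. Since the
$e_i$ are mutually exclusive, a point is an $i$-marker for at most one $i$. A vertex
of kind $j$ has successors in both $Z(b_0)$ and $Z(b_j)$, so no vertex is a marker.

Consider the $R$-successors of a vertex $v$ of kind $j$ that are not vertices. They
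are of three sorts.
\begin{itemize}
\item A point in $Z(b_i)$, with $i\in\{0,j\}$. It is an $i$-marker and all its
successors satisfy $e_i$, so it satisfies none of $\kappa_1,\dots,\kappa_k$.
\item For $\mathbf{S4}_n$, a point $m_{vw}$ where $w$ is a vertex. Its successors
are itself and $w$. Through $w$ it reaches points satisfying two different formulas
$e_i$ in two steps, so it is not a marker. Hence it has no marker among its
successors, and satisfies none of $\kappa_1,\dots,\kappa_k$.
\item For $\mathbf{S4}_n$, a point $m_{vb_i}$ with $i\in\{0,j\}$. Its successors are
itself and the points of $Z(b_i)$, so it is not an $i'$-marker for any $i'\neq i$.
Hence all markers among its successors are $i$-markers, and it satisfies none of
$\kappa_1,\dots,\kappa_k$.
\end{itemize}
This proves (2). It also shows that $v$ satisfies $\Diamond\mu_i$ exactly for
$i\in\{0,j\}$, which gives (1).
\end{pfclaim}

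So $\M$ realizes $\G$ under $I$. By Lemma~\ref{l:transfer}(2) and (\ref{e:subst}),
$\sigma(\Phi^I)$ is false at $h$ in $\N'$, and $\sigma$ does not unify the premise.
Thus the rule is admissible, and the theorem follows from
Proposition~\ref{p:minsky}.
\end{proof}

\section{Concluding remarks}

We end with two questions that our method leaves open. The first concerns frames of
bounded branching. Unification is decidable when each point has at most one
successor \cite{bt}, but the hub of the machine graph may have infinitely many.
Lemma~\ref{l:stable} is insensitive to branching, so what is needed for a bound of
two or more successors is another way of presenting a computation.

The second concerns parameter-free admissibility in symmetric logics such as
$\mathbf{KTB}$ and $\mathbf{S5}_n$. The proof of Theorem~\ref{t:adm} adds new points
without affecting the old ones, which is impossible when edges can be traversed in
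both directions.

More generally, Lemma~\ref{l:stable} suggests a way of removing nominals from other
problems that ask for the existence of a formula. A formula being sought can use
only finitely much information about a named point, and it can be made to report
locally when the candidates for that point disagree. It would be interesting to know
how far this principle extends.

\end{document}
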